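\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Hypergraphs of large girth]
{Hypergraphs of large girth from a division algebra in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We prove that the probabilistic lower bound for the number of edges of an $r$-uniform hypergraph without Berge cycles of length at most $g$ can be improved by a power of the number of vertices, for every $r$ and every $g\geq 9$. The exponent $1+\frac1{g-1}$ is replaced by $1+\frac9{8g-1}-o(1)$. The hypergraphs come from quotients of a $(q^3+1,q+1)$-biregular tree by unitary groups of a division algebra of degree $3$ over a function field. We deduce that the Erd\H{o}s--Sachs bound for regular uniform hypergraphs is exponentially far from optimal for all but finitely many pairs of degrees, and we obtain longer optimal locally recoverable codes.

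\tableofcontents

\section{Introduction}

We prove a new lower bound for $\ex_r(n,g)$, the largest number of edges of an $r$-uniform hypergraph on $n$ vertices which has no Berge cycle of length at most $g$. For fixed $r\geq 2$ and $g\geq 3$ we show that
$$\ex_r(n,g)\geq n^{1+\frac{9}{8g-1}-o(1)}.$$
We then give two applications, to regular hypergraphs of fixed degree and to coding theory.

The classical estimates, for fixed $r$ and $g$, are
\begin{equation}\label{classical}
n^{1+\frac1{g-1}}\ll \ex_r(n,g)\ll n^{1+\frac1{\lfloor g/2\rfloor}}.
\end{equation}
The upper one is a Moore bound (see \cite{Ho}). The lower one is obtained by deleting edges from a random hypergraph, and is a case of the bound of Brown, Erd\H{o}s and S\'os \cite{BES}. It has been improved by a power of $\log n$ (see \cite{ST}). For graphs, that is for $r=2$, the random exponent was beaten by the constructions of Margulis \cite{Ma} and of Lubotzky, Phillips and Sarnak \cite{LPS}, and later by that of Lazebnik, Ustimenko and Woldar \cite{LUW}. It is a natural problem to do the same for hypergraphs.

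For $r\geq 3$ this was done for some small values of $g$. The case $g=3$ is due to Ruzsa and Szemer\'edi \cite{RS} and to Erd\H{o}s, Frankl and R\"odl \cite{EFR}. The case $g=4$ is due to Lazebnik and Verstra\"ete \cite{LV} when $r=3$, and to Ruzsa in general (see \cite{TV}). Generalized hexagons and octagons give good examples for $g=5$ and $g=7$, but by the theorem of Feit and Higman \cite{FH} there is no finite thick generalized polygon for larger $g$. One may also regard a bipartite graph of large girth as an incidence graph (\cite{FLSUW}, \cite{EL}). This is efficient when the degree of the hypergraph is comparable with $r$. When $r$ is fixed and the degree grows, the graphs quoted above only give an exponent close to $1+\frac{2}{3g}$, which is worse than (\ref{classical}).

To our knowledge, no exponent larger than $1+\frac1{g-1}$ has been published for any $r\geq3$ and $g\geq 9$. Our bound gives one in all these cases. We do not determine the order of magnitude of $\ex_r(n,g)$: the gap with the upper bound in (\ref{classical}) remains large.

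Several of our tools have a history. Girth is estimated from a congruence on a trace in \cite{LPS} and \cite{Ma}, and so are systoles in \cite{KSV}. We use a congruence on the reduced norm of $\gamma-1$, which cannot vanish in a division algebra. The cyclic algebra we work with is the one of Cartwright and Steger \cite{CS}, here equipped with an involution. Quotients of the tree of $U_3$ by arithmetic groups of characteristic zero were studied for their spectra in \cite{BFG}, where division algebras are used, and in \cite{EFMP}, where the girth is also shown to be logarithmic. Finally, substituting small hypergraphs for the edges of a large one is an old device, which has been applied in particular to generalized polygons. We claim no originality for it.

Section 2 is local. We describe the tree and bound the distance by which an isometry moves a vertex in terms of a determinant. We include the proofs, in order to make clear that characteristic $2$ is allowed.

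In Section 3 we fix the vocabulary, prove two elementary lemmas on hypergraphs and state the theorems.

They are proved in Section 4. The algebra is the ring of fractions of a principal ideal domain, so no volume formula or approximation theorem is needed.

Section 5 contains the two applications.

\section{Local}

\subsection{Basic facts}\label{localfacts}

Let $q$ be a prime power. Let $K_0$ be a local field with residue field $\F_q$ and $K$ its unramified quadratic extension. We write $O$ for the ring of integers of $K$ and $v$ for its normalized valuation. We fix a uniformizer $\varpi$ of $K$ lying in $K_0$.

Let $V$ be a $K$-vector space of dimension $3$ with a non degenerate hermitian form $h$. The dual of an $O$-lattice $M\subset V$ is $M^\vee=\{z\in V:\ h(z,M)\subset O\}$. We assume that $V$ contains a self-dual lattice, and we denote by $U(V)$ the group of isometries of $h$.

We recall three facts on non degenerate hermitian spaces over $\F_{q^2}$. Such a space has an orthonormal basis. It has $q+1$ isotropic lines in dimension $2$, and $q^3+1$ in dimension $3$. In dimension $3$, two distinct isotropic lines are never orthogonal, since there is no totally isotropic plane.

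Every unit of $K_0$ is the norm of a unit of $K$. Lifting a basis from the residue field and applying the Gram--Schmidt process, one sees that every self-dual lattice has an orthonormal basis. Hence $U(V)$ is transitive on self-dual lattices.

\begin{lemme}\label{order}
Let $\Lambda$ be a self-dual lattice and $j\geq 1$. The isometries of $\Lambda$ of determinant $1$ induce at most $q^{8j}$ automorphisms of $\Lambda/\varpi^j\Lambda$.
\end{lemme}

{\bf Proof.} For $j=1$ the image lies in $SU_3(\F_q)$, which has order $q^3(q^2-1)(q^3+1)<q^8$. Let $i\geq1$, and suppose that $1+\varpi^iX$ is the matrix, in an orthonormal basis, of an isometry of determinant $1$, with $X$ integral. Then the reduction of $X$ modulo $\varpi$ is skew-hermitian and has trace zero. The skew-hermitian matrices form an $\F_q$-space of dimension $9$, on which the trace is not identically zero. So there are at most $q^8$ possible reductions, and the lemma follows by induction.\qed

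\subsection{The tree}

We say that a lattice $M$ is {\bf almost self-dual} if $\varpi M^\vee\subset M\subset M^\vee$ and $M^\vee/M$ has dimension $2$ over $\F_{q^2}$. Let $\T$ be the bipartite graph whose vertices are the self-dual lattices $\Lambda$ and the almost self-dual lattices $M$, with $\Lambda$ joined to $M$ when $M\subset\Lambda$. In this case $M\subset\Lambda\subset M^\vee$, and both quotients have length one. The graph $\T$ is the Bruhat--Tits tree of $U(V)$ (\cite{Ti}). We only need the following.

\begin{lemme}\label{tree}
{\rm (a)} A self-dual lattice has $q^3+1$ neighbours in $\T$, and an almost self-dual lattice has $q+1$.

{\rm (b)} The graph $\T$ has no cycle.
\end{lemme}

{\bf Proof.} (a) For a neighbour $M$ of $\Lambda$, set $\ell(M,\Lambda)=\varpi M^\vee/\varpi\Lambda$. This is a line of the hermitian space $\Lambda/\varpi\Lambda$, and its orthogonal is $M/\varpi\Lambda$. The condition $\varpi M^\vee\subset M$ says exactly that the line is isotropic. So the neighbours of $\Lambda$ correspond to the isotropic lines of $\Lambda/\varpi\Lambda$. In the same way, $\varpi h$ induces a non degenerate hermitian form on $M^\vee/M$, and the neighbours of $M$ correspond to its isotropic lines.

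(b) Let $\Lambda_0,M_1,\Lambda_1,\dots,M_l,\Lambda_l$ be a walk with $l\geq1$, $\Lambda_{i-1}\neq\Lambda_i$ and $M_i\neq M_{i+1}$. Then $\Lambda_{i-1}\cap\Lambda_i=M_i$. Let $i<l$ and $z\in\Lambda_{i-1}\setminus M_i$. We have $z\in M_i^\vee\setminus\Lambda_i$, so $\varpi z$ lies in $\Lambda_i$ and its class spans $\ell(M_i,\Lambda_i)$. This line is distinct from $\ell(M_{i+1},\Lambda_i)$, hence not orthogonal to it. Therefore $\varpi z\in\Lambda_i\setminus M_{i+1}$.

Starting from $z\in\Lambda_0\setminus M_1$, we get $\varpi^{l-1}z\in\Lambda_{l-1}\setminus M_l$. This vector belongs to $\Lambda_0$ and not to $\Lambda_l$. So the walk is not closed.\qed

\subsection{Displacement and determinant}

\begin{lemme}\label{pole}
Let $\gamma\in U(V)$ and let $\Lambda$ be a self-dual lattice. If $\Lambda$ and $\gamma\Lambda$ are joined by a walk of length $2l$ in $\T$, then $v(\det(\gamma-1))\geq -l$.
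\end{lemme}

{\bf Proof.} Let $\Lambda=\Lambda_0,\Lambda_1,\dots,\Lambda_l=\gamma\Lambda$ be the self-dual lattices of the walk and let $\Sigma$ be their sum. Each $\Lambda_i/(\Lambda_{i-1}\cap\Lambda_i)$ has length at most one, so $\Sigma/\Lambda$ has length at most $l$. Since $(\gamma-1)\Lambda\subset\Sigma$, the result follows by taking third exterior powers.\qed

\section{Main result}

\subsection{Basic facts}

A hypergraph is {\bf $r$-uniform} if each edge has $r$ vertices, and {\bf $d$-regular} if each vertex lies in $d$ edges. All our hypergraphs are finite and have at least one vertex. The incidence graph of a hypergraph is the bipartite graph in which each edge is joined to its vertices. A {\bf Berge cycle} of length $l\geq2$ is a cycle of length $2l$ in the incidence graph. In other words, it consists of distinct vertices $v_i$ and distinct edges $f_i$, $i\in\Z/l\Z$, with $v_i\in f_{i-1}\cap f_i$. The {\bf girth} of a hypergraph is the least length of a Berge cycle. So $\ex_r(n,g)$ refers to hypergraphs of girth greater than $g$.

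In a graph, a pair of parallel edges counts as a cycle of length $2$. A walk is {\bf reduced} if it never uses the same edge twice in succession. A closed reduced walk of positive length contains a cycle.

\begin{lemme}\label{substitution}
Let $r,g\geq2$ and let $H$ be a hypergraph of girth greater than $g$. For each edge $e$ of $H$, let $H_e$ be an $r$-uniform hypergraph of girth greater than $g$ with vertex set $e$. Then the $H_e$ have pairwise disjoint sets of edges, and their union has girth greater than $g$.
\end{lemme}

{\bf Proof.} Two edges of $H$ share at most one vertex. So each edge $f$ of the union is contained in a unique edge $e(f)$ of $H$. Consider a Berge cycle $(v_i,f_i)$ of length $l$ in the union. If all the $e(f_i)$ are equal, it lies in one $H_e$, and $l>g$.

Otherwise, keep only the vertices $v_i$ such that $e(f_{i-1})\neq e(f_i)$. There are at least two of them, and $e(f_i)$ is constant between two consecutive ones. We get a closed walk of length at most $2l$ in the incidence graph of $H$. Consecutive vertices of $H$ on this walk are distinct, and so are consecutive edges of $H$. So the walk is reduced, and again $l>g$.\qed

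\begin{lemme}\label{degrees}
Let $B$ be a finite bipartite graph with $b$ edges, with all degrees equal to $s$ on one side and to $t$ on the other, and with no cycle of length at most $2g$, where $g\geq2$. Let $2\leq r\leq s$ and $2\leq d\leq t$. Then there is an $r$-uniform $d$-regular hypergraph of girth greater than $g$ with $rb$ vertices.
\end{lemme}

{\bf Proof.} Order cyclically the edges at each vertex of $B$. Replace a vertex of the first side by $sd$ new vertices, $d$ for each of the $s$ intervals of length $r$ in the cyclic order (intervals are indexed by their starting point). Replace a vertex of the second side by $tr$ new vertices, $r$ for each of the $t$ intervals of length $d$.

An edge of $B$ belongs to the intervals of exactly $rd$ new vertices at each of its ends. Join these two sets by a perfect matching. We obtain a bipartite graph $B'$ with degrees $r$ and $d$ and with $rdb$ edges. The natural map $B'\to B$ is injective on the edges at each vertex, so it sends a cycle to a closed reduced walk. Hence $B'$ has no cycle of length at most $2g$. It is the incidence graph of the required hypergraph.\qed

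\subsection{Statement of the theorems}

For $g\geq3$ we set
\begin{equation}\label{defa}
a(g)=2g+2\left\lfloor\frac{g+1}{3}\right\rfloor,\qquad\text{so that}\qquad 8\leq a(g)\leq\frac{8g+2}{3}.
\end{equation}

\begin{theo}\label{construction} {\bf Regular hypergraphs of large girth.}

For every prime power $q$ and every $g\geq3$ there is a $(q+1)$-uniform $(q^3+1)$-regular hypergraph of girth greater than $g$ whose number of vertices is at most
$$(q^2+q+1)\,q^{a(g)-2}\leq 2q^{a(g)}.$$
\end{theo}

\begin{theo}\label{turan} {\bf Lower bound for $\ex_r(n,g)$.}

For every $r\geq2$ and $g\geq3$ there is $c>0$ such that, for all $n\geq r$,
$$\ex_r(n,g)\ \geq\ c\,\frac{n^{1+\frac{3}{a(g)-1}}}{(\log n)^5}\ \geq\ c\,\frac{n^{1+\frac{9}{8g-1}}}{(\log n)^5}.$$
\end{theo}

Notice that $\frac9{8g-1}>\frac1{g-1}$ exactly when $g\geq9$.

In a hypergraph of girth greater than $g$, any $g$ edges form a forest, so they cover more than $g(r-1)$ vertices. Theorem \ref{turan} therefore also improves, for $g\geq 9$, the exponent $\frac g{g-1}$ given in \cite{BES} for $r$-uniform hypergraphs with no $g$ edges on $g(r-1)$ vertices.

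\section{The proof}

\subsection{The division algebra}

Set $k=\F_{q^2}$ and $L=\F_{q^6}$. For $b\in L$ we write $\sigma(b)=b^{q^2}$, $\bar b=b^{q^3}$ and $N(b)=b\,\sigma(b)\,\sigma^2(b)$. On $k$ we have $\bar b=b^q$. Let
$$R=L[\tau,\tau^{-1}],\qquad \tau b=\sigma(b)\tau,$$
be the ring of skew Laurent polynomials. It has no zero divisors, and its units are the monomials $b\tau^i$ with $b\neq0$. By Euclidean division, every right ideal of $R$ is principal.

The centre of $R$ is $A=k[x,x^{-1}]$, where $x=\tau^3$, and $R$ is free of rank $9$ over $A$. Set $E=k(x)$ and $D=R\otimes_AE$. Then $D$ is a central division algebra of degree $3$ over $E$. It is contained in the skew field $L((\tau))$.

The reduced norm $\Nrd:D\to E$ is the determinant in the representation over $L(x)$ given by
$$b\mapsto\diag(b,\sigma(b),\sigma^2(b)),\qquad
\tau\mapsto\begin{pmatrix}0&1&0\\0&0&1\\x&0&0\end{pmatrix}.$$
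In particular $\Nrd(R)\subset A$. This representation extends to $L((\tau))$, and sends $1+\tau L[[\tau]]$ to matrices which are unitriangular modulo $x$. So, for $y\in D^\times$,
\begin{equation}\label{leading}
y\in b\tau^i(1+\tau L[[\tau]])\quad\Longrightarrow\quad \Nrd(y)\in N(b)\,x^i\,(1+xk[[x]]).
\end{equation}

The formula $(b\tau^i)^*=\tau^{-i}\bar b$ defines an anti-automorphism of order two of $R$, because $\sigma$ commutes with $b\mapsto\bar b$. It extends to $D$. On $E$ it raises constants to the power $q$ and sends $x$ to $x^{-1}$. As for any anti-automorphism, we have $\Nrd(y^*)=\Nrd(y)^*$.

For $\zeta\in k\cup\{\infty\}$, let $v_\zeta$ be the valuation of $E$ at $x=\zeta$. For $f\in E^\times$ we have
\begin{equation}\label{star}
v_\infty(f)=v_0(f^*),\qquad\text{and}\qquad v_\zeta(f)=v_\zeta(f^*)\ \text{ if }\ \zeta^{q+1}=1.
\end{equation}

\subsection{Completions}

Let $\zeta\in k$ with $\zeta^{q+1}=1$. We denote by $A_\zeta=k[[x-\zeta]]$, $E_\zeta$, $R_\zeta$ and $D_\zeta$ the completions at $x=\zeta$. By (\ref{star}) the involution extends to them. It is not trivial on the residue field $k$. So $E_\zeta$ is an unramified quadratic extension of the field of its fixed points, and the latter has residue field $\F_q$.

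\begin{lemme}\label{split}
There are a hermitian space $V_\zeta$ of dimension $3$ over $E_\zeta$, a self-dual lattice $\Lambda_\zeta\subset V_\zeta$ and an isomorphism $D_\zeta\simeq\End(V_\zeta)$ which sends $R_\zeta$ onto $\End(\Lambda_\zeta)$ and $*$ to the adjoint.
\end{lemme}

{\bf Proof.} Set $\Lambda_\zeta=L[[x-\zeta]]$, on which $\sigma$ acts through the coefficients, and $V_\zeta=\Lambda_\zeta\otimes_{A_\zeta} E_\zeta$. The extension $V_\zeta/E_\zeta$ is unramified, so the unit $x$ is the norm of a unit $\beta$ of $\Lambda_\zeta$. Let $L$ act on $\Lambda_\zeta$ by multiplication and $\tau$ by $\beta\sigma$. This defines a morphism $R_\zeta\to\End_{A_\zeta}(\Lambda_\zeta)$ between free $A_\zeta$-modules of rank $9$. It is injective modulo $x-\zeta$, because $1,\sigma,\sigma^2$ are linearly independent over $L$. So it is an isomorphism.

An involution of the second kind on $\End(V_\zeta)$ is the adjoint for a non degenerate hermitian form $h$ (\cite{KMRT}, Theorem 4.2). Since $*$ preserves $\End(\Lambda_\zeta)$, the dual of $\Lambda_\zeta$ is stable under $\End(\Lambda_\zeta)$, hence is a scalar multiple of $\Lambda_\zeta$. After multiplying $h$ by a power of a uniformizer fixed by $*$, the lattice $\Lambda_\zeta$ is self-dual.\qed

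Under this isomorphism $\Nrd$ becomes the determinant. From now on $\T$ is the graph attached to $V_1$, that is to the place $x=1$, and $\Lambda_1$ is its base vertex.

\subsection{The unitary group}

Set $R'=R[\frac1{x-1}]$ and $A'=A[\frac1{x-1}]$. These rings are stable under $*$, and $R'\cap R_1=R$. Let
$$\Gamma=\{\gamma\in R':\ \gamma^*\gamma=1\}.$$
This is a subgroup of $U(V_1)$, so it acts on $\T$. The subgroup
$$S=\{b\tau^i:\ b\bar b=1,\ i\in\Z\}$$
of $\Gamma$ is contained in $R^\times$, so it fixes $\Lambda_1$.

\begin{prop}\label{transitive}
The group $\Gamma$ is transitive on the self-dual lattices of $V_1$.
\end{prop}

{\bf Proof.} Let $\Lambda$ be self-dual. By \ref{localfacts} we may write $\Lambda=u\Lambda_1$ with $u\in D_1$ and $u^*u=1$. Choose $e\geq0$ such that $(x-1)^eR_1\subset uR_1\subset(x-1)^{-e}R_1$, and set $I=R'\cap uR_1$. This is a right $R$-module and
$$(x-1)^eR\subset I\subset(x-1)^{-e}R.$$
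So $I=yR$ for some $y\in R'$. Since $(x-1)^e\in yR$, the element $y$ is a unit of $R'$.

The quotient $(x-1)^{-e}R/(x-1)^eR$ does not change under completion, so $I$ is dense in $uR_1$. Hence $yR_1=uR_1$, that is $y=uw$ with $w\in R_1^\times$. Then $y^*y=w^*w$ is a unit both in $R'$ and in $R_1$. It is thus a unit $c\tau^i$ of $R$. As it is fixed by $*$, we have $i=0$ and $c\in\F_{q^3}^\times$.

Write $c=b\bar b$ with $b\in L$, and set $\gamma=yb^{-1}$. Then $\gamma\in\Gamma$ and $\gamma\Lambda_1=uwb^{-1}\Lambda_1=\Lambda$.\qed

\subsection{Congruence subgroups}

Fix $\zeta\in k$ with $\zeta^{q+1}=1$ and $\zeta\neq1$. Then $R'\subset R_\zeta$, so $\Gamma$ acts on $\Lambda_\zeta$ by isometries. For $m\geq1$ and $j\geq0$ we set
$$\Gamma(m,j)=\{\gamma\in\Gamma:\ \gamma-1\in\tau^mL[[\tau]]\ \text{ and }\ \gamma-1\in(x-\zeta)^jR_\zeta\}.$$
This is a normal subgroup of $\Gamma$.

\begin{prop}\label{orbits}
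The number of orbits of $\Gamma(m,j)$ on the self-dual lattices of $V_1$ is at most $(q^2+q+1)\,q^{6(m-1)+8j}$.
\end{prop}

{\bf Proof.} Let $\gamma\in\Gamma$. Then $\Nrd(\gamma)$ is a unit of $A'$, so it has the form $cx^i(x-1)^e$ with $c\in k^\times$. The relation $\Nrd(\gamma)^*\Nrd(\gamma)=1$ gives $e=0$, by (\ref{star}), and then
\begin{equation}\label{norm}
\Nrd(\gamma)=cx^i,\qquad c^{q+1}=1.
\end{equation}

Let $\lambda(\gamma)=b\tau^i$ be the term of lowest degree of $\gamma$ in $L((\tau))$. The map $\lambda:\Gamma\to R^\times$ is a morphism. Its kernel is $\Gamma(1,0)$ and it is the identity on $S$. By (\ref{leading}) and (\ref{norm}), its image is contained in
$$S'=\{b\tau^i:\ N(b)^{q+1}=1,\ i\in\Z\}.$$
By Proposition \ref{transitive}, the number of orbits of $\Gamma(1,0)$ is therefore at most
$$[\Gamma:\Gamma(1,0)S]\leq[S':S]=\frac{(q+1)(q^4+q^2+1)}{q^3+1}=q^2+q+1.$$

The index of $\Gamma(m,0)$ in $\Gamma(1,0)$ is at most that of $1+\tau^mL[[\tau]]$ in $1+\tau L[[\tau]]$, which is $q^{6(m-1)}$. Finally, (\ref{leading}) and (\ref{norm}) show that the elements of $\Gamma(1,0)$ have reduced norm $1$. So the index of $\Gamma(m,j)$ in $\Gamma(m,0)$ is at most $q^{8j}$, by Lemmas \ref{split} and \ref{order}.\qed

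The next proposition is the reason for working in a division algebra.

\begin{prop}\label{displacement}
Let $\gamma\in\Gamma(m,j)$, $\gamma\neq1$, and let $\Lambda$ be a self-dual lattice of $V_1$. If $\Lambda$ and $\gamma\Lambda$ are joined by a walk of length $2l$ in $\T$, then $l\geq2m+3j$.
\end{prop}

{\bf Proof.} Set $f=\Nrd(\gamma-1)\in A'$. As $D$ is a division algebra, $f\neq0$. We estimate $f$ at every place of $E$.

- By (\ref{leading}), $v_0(f)\geq m$.

- We have $f^*=\Nrd(\gamma^{-1}-1)$ and $\gamma^{-1}\in\Gamma(m,j)$. So $v_\infty(f)=v_0(f^*)\geq m$.

- As $\gamma-1\in(x-\zeta)^j\End(\Lambda_\zeta)$, we have $v_\zeta(f)\geq3j$.

- By Lemma \ref{pole}, $v_1(f)\geq-l$.

- At all other places $f$ is integral, since $f\in A'$.

\noindent The divisor of $f$ has degree zero, so $2m+3j-l\leq0$.\qed

\subsection{Proof of Theorem \ref{construction}}

As $g\geq3$, we may write $g+1=2m+3j$ with $m\in\{1,2,3\}$ and $j\geq0$. For these values of $m$ we have $\lfloor 2m/3\rfloor=m-1$. So $\lfloor(g+1)/3\rfloor=m+j-1$ and
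$$a(g)-2=6(m-1)+8j.$$

The group $\Gamma(m,j)$ preserves the two sides of $\T$. An element which fixes a vertex of $\T$ moves some self-dual lattice by a distance at most $2$, so it is trivial by Proposition \ref{displacement}. The action is thus free, and $\T$ is a covering of the bipartite graph $B=\Gamma(m,j)\backslash\T$. By Lemma \ref{tree} (a), the degrees of $B$ are $q^3+1$ and $q+1$.

A cycle of length $2l$ in $B$, with $l\geq1$, lifts to a reduced walk of length $2l$ from some self-dual lattice $\Lambda$ to $\gamma\Lambda$, where $\gamma\in\Gamma(m,j)$. By Lemma \ref{tree} (b) we have $\gamma\neq1$. Proposition \ref{displacement} gives $l\geq g+1$.

So $B$ is the incidence graph of a $(q+1)$-uniform $(q^3+1)$-regular hypergraph of girth greater than $g$, whose vertices are the orbits of self-dual lattices. Their number is bounded as stated by Proposition \ref{orbits}.\qed

\subsection{End of the proof}

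We now prove Theorem \ref{turan}. Write $a=a(g)$ and $\alpha=\frac3{a-1}$, so that $3+\alpha=a\alpha$. Set
$$\rho(n)=\frac{\ex_r(n,g)}{n},\qquad \psi(n)=\frac{\rho(n)}{n^\alpha}.$$
For large $n$, let $q$ be the largest power of $2$ such that $2q^a\leq n$. Then $q^a/n>2^{-a-1}$. There is $n_0>r$, depending only on $r$ and $g$, such that $q\geq2$ and $r\leq q+1\leq\sqrt n$ whenever $n\geq n_0$.

Let $n\geq n_0$ and let $H$ be the hypergraph given by Theorem \ref{construction}. It has $n'\leq n$ vertices and $n'(q^3+1)/(q+1)$ edges. On each edge of $H$ we put an $r$-uniform hypergraph of girth greater than $g$ with $\ex_r(q+1,g)$ edges. By Lemma \ref{substitution}, the union has girth greater than $g$ and has $n'(q^3+1)\rho(q+1)$ edges. Take $\lfloor n/n'\rfloor\geq n/(2n')$ disjoint copies of it and add isolated vertices. We get $\rho(n)\geq\frac12q^3\rho(q+1)$. Hence
$$\psi(n)\ \geq\ \frac12\left(\frac{q^a}{n}\right)^{\alpha}\psi(q+1)\ \geq\ 2^{-5}\psi(q+1),$$
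because $\alpha(a+1)\leq4$ when $a\geq8$.

We repeat this step, which replaces $n$ by an integer between $r$ and $\sqrt n$. After at most $\log_2\log_2n$ steps we reach an integer of the interval $[r,n_0)$. On this interval $\psi$ is at least some constant $c_0>0$, since a single edge has no cycle. So $\psi(n)\geq c_0(\log_2n)^{-5}$ for all $n\geq r$. This is the first inequality of the theorem. The second follows from (\ref{defa}).\qed

\section{Two applications}

{\bf 1.} Let $r,d\geq2$, not both equal to $2$. Let $n(r,d,g)$ be the least number of vertices of an $r$-uniform $d$-regular hypergraph of girth greater than $g$, and set
$$\kappa(r,d)=\liminf_{g\to\infty}\frac{\log n(r,d,g)}{g\,\log\big((r-1)(d-1)\big)}.$$
The Moore bound gives $\kappa(r,d)\geq\frac12$. The method of Erd\H{o}s and Sachs \cite{ES} gives $\kappa(r,d)\leq1$, as does Gallager's construction of parity-check matrices \cite{Ga}. The problem of narrowing this interval is studied in \cite{EL}. The graphs of \cite{LPS} and \cite{LUW} improve the upper bound when $\log r$ and $\log d$ are close enough to each other. Theorem \ref{construction} covers the complementary range.

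\begin{cor}\label{fixed}
{\rm (a)} If $q$ is a prime power with $q+1\geq\min(r,d)$ and $q^3+1\geq\max(r,d)$, then $n(r,d,g)\leq C\,q^{8g/3}$ for all $g\geq3$, where $C$ does not depend on $g$.

{\rm (b)} For fixed $r$, we have $\limsup_{d\to\infty}\kappa(r,d)\leq\frac89$.

{\rm (c)} We have $\kappa(r,d)\leq\frac{24}{25}+o(1)$ when $\max(r,d)\to\infty$. In particular $\kappa(r,d)<1$ for all but finitely many pairs $(r,d)$.
\end{cor}

{\bf Proof.} (a) Apply Lemma \ref{degrees} to the incidence graph of the hypergraph of Theorem \ref{construction}, exchanging its two sides if $r>d$, and use (\ref{defa}).

(b) and (c). Set $u=\min(r,d)-1$, $w=\max(r,d)-1$ and $\theta=\log u/\log w\in[0,1]$. Take for $q$ a power of $2$ between $\max(u,w^{1/3})$ and twice this number. By (a), when $w\to\infty$ we have, uniformly in $\theta$,
$$\kappa(r,d)\leq\frac83\cdot\frac{\max(\theta,1/3)}{1+\theta}+o(1).$$
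This proves (b). The main term is at most $\frac{24}{25}$ if $\theta\leq\frac9{16}$.

Suppose now $\theta\geq\frac9{16}$. For large $w$ there is a prime $p\equiv1\bmod4$ between $w$ and $2w$. By \cite{LPS} there are bipartite $(p+1)$-regular graphs, with an arbitrarily large number $n$ of vertices, all of whose cycles have length at least $\frac43\log_pn-O(1)$. Lemma \ref{degrees} then gives $n(r,d,g)\ll p^{3g/2}$ for infinitely many $g$. So
$$\kappa(r,d)\leq\frac{3}{2(1+\theta)}+o(1)\leq\frac{24}{25}+o(1),$$
which ends the proof.\qed

For instance, with $q=2$ we get $(3,6)$-regular parity-check matrices whose Tanner graph has no cycle of length at most $2g$ and whose size is $O(6.35^g)$. Gallager's bound is $O(10^g)$.

\medskip

{\bf 2.} A linear code has {\bf locality} $s$ if each coordinate is a linear combination of at most $s$ other ones. If such a code has length $n$, dimension $k$ and minimum distance $\delta$, then $\delta\leq n-k-\lceil k/s\rceil+2$ (\cite{GHSY}). The code is called {\bf optimal} when equality holds. One asks how long an optimal code over $\F_Q$ can be, when $s$ and $\delta$ are fixed and $Q$ grows.

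Set $t=\lfloor(\delta-1)/2\rfloor$. Xing and Yuan \cite{XY} related this question to hypergraphs of girth greater than $t$. For large $t$, the lengths obtained in \cite{XY} and \cite{ST} are $Q^{1+\frac1{t-1}}$, up to logarithmic factors. The following corollary has a larger exponent.

\begin{cor}
Let $\delta\geq19$ and $s\geq\delta-1$. For every large prime power $Q$ there is an optimal code over $\F_Q$ with locality $s$, minimum distance $\delta$ and length at least $Q^{1+\frac9{8t-1}-o(1)}$.
\end{cor}

{\bf Proof.} We recall the argument of \cite{XY}. Take an $(s+1)$-uniform hypergraph of girth greater than $t$, with vertex set $\F_Q$ and with $m=\ex_{s+1}(Q,t)$ edges. The code consists of the $\F_Q$-valued functions $c$ on the incident pairs $(z,e)$ such that
$$\sum_{z\in e}c(z,e)=0\ \text{ for every edge }e,\qquad \sum_{(z,e)}c(z,e)z^i=0\ \text{ for }1\leq i\leq\delta-2.$$
It has locality $s$, length $n=m(s+1)$ and dimension $k\geq ms-\delta+2>(m-1)s$. Hence $n-k-\lceil k/s\rceil+2\leq\delta$.

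Suppose that a non zero word $c$ has weight at most $\delta-1$. The second relation also holds for $i=0$, by summing the first ones. Vandermonde's determinant then shows that $\sum_{e\ni z}c(z,e)=0$ for every $z$. So the support of $c$ is a subgraph of the incidence graph with no vertex of degree one. It contains a cycle of length at most $\delta-1$, that is a Berge cycle of length at most $t$, which is impossible.

The minimum distance is therefore $\delta$ and the code is optimal. The bound on its length is Theorem \ref{turan}.\qed

\end{document}
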